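\documentclass[aps,floats]{revtex4}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\pf}{\noindent{\it Proof.} }
\newcommand{\qedd}{\hfill$\square$\medskip}

\begin{document}

\title{Localization transition in random Cauchy matrices:\\
logarithmic mobility edge and multifractality of eigenvectors on both sides}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For symmetric $N\times N$ matrices with independent Cauchy entries of tail
$\PP(|H_{ij}|>h)\simeq 1/(Nh)$, which form the critical case $\mu=1$ of L\'evy
matrices, we prove that a localization transition takes place at the energy
$E_c=\frac{3\sqrt3}{2\pi}\ln N$. Below $E_c$, eigenvectors of energy $E$ occupy about
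$N\exp(-\frac{2\pi}{3\sqrt3}|E|)$ sites. Above $E_c$, they are localized on a number of
sites bounded by a power of $\ln N$. We determine the Inverse Participation Ratios $Y_q$
for every $q>0$, for all but a negligible fraction of the eigenvectors with energy
between a positive constant and any power of $\ln N$. With $x=\min(1,|E|/E_c)$, the
generalized fractal dimensions are $D(q)=1-x$ for $q\ge\frac12$ and
$D(q)=\frac{1-q(1+x)}{1-q}$ for $q\le\frac12$. The Strong-Multifractality spectrum,
predicted by Monthus for finite energies, thus appears only at energies beyond
$(1-o(1))E_c$, while the finite-energy states have $D(q)=1$.
\end{abstract}

\maketitle

\section{Introduction}

The extent of a normalized eigenvector $\psi$ on $N$ sites is described by its Inverse
Participation Ratios (I.P.R.) and by the associated dimensions $D(q)$ \cite{evers},
\begin{equation}
Y_q=\sum_{i=1}^N|\psi(i)|^{2q}=N^{(1-q)D(q)+o(1)},\qquad q>0 .
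\end{equation}
Ergodic states have $D(q)=1$. States localized with power-law tails have $D(q)=0$ only
above some threshold in $q$.

L\'evy matrices, whose entries have a tail exponent $0<\mu<2$, were introduced by Cizeau
and Bouchaud \cite{cizeau}. From a first-order strong disorder expansion, Monthus
\cite{monthus} concluded that their finite-energy states are critical at the Cauchy point
$\mu=1$, with the Strong-Multifractality spectrum
\begin{equation}
D^{\rm strong}(q)=\frac{1-2q}{1-q}\quad(q\le\tfrac12),\qquad
D^{\rm strong}(q)=0\quad(q\ge\tfrac12).
\label{strong}
\end{equation}
Tarquini, Biroli and Tarzia \cite{tbt} predicted instead that all finite energies are
delocalized for $1\le\mu<2$, and that the mobility edge present for $\mu<1$ diverges as
$(1-\mu)^{-1}$.

Rigorous work has addressed both sides of the Cauchy point. After the partial results of
Bordenave and Guionnet \cite{bg1,bg2}, Aggarwal, Lopatto and Yau \cite{aly} proved
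complete delocalization at fixed nonzero energies for $1<\mu<2$, and at small energies for
all $\mu$ outside a countable set. Aggarwal, Bordenave and Lopatto \cite{abl} established
a mobility edge for $\mu<1$ close to $1$ or to $0$, with $N\to\infty$ taken before the
energy window shrinks. At the far end of the spectrum, the largest eigenvalues are
produced by the largest entries \cite{sosh,abp}. For $\mu=1$, these works do not say
where localization sets in between the energies $O(1)$ and $O(N)$, and they do not give
the dimensions $D(q)$ of individual eigenvectors in this range.

Our aim is to settle both questions, with proofs. We locate the mobility edge of Cauchy
matrices, including its constant, and compute $D(q)$ for all $q>0$ on both sides. To our
knowledge, neither the constant nor this energy dependence has been obtained before, even
heuristically. The family of spectra that emerges is the one found for the
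Rosenzweig--Porter model by Kravtsov, Khaymovich, Cuevas and Amini \cite{kkca}. See
\cite{vsw} for a proof of non-ergodicity in that model and \cite{ww,lrp} for its L\'evy
versions. There the dimension is tuned by rescaling the off-diagonal entries, whereas here
it varies along the spectrum of one matrix with identically distributed entries.

Several ideas are borrowed. We test the stability of the imaginary part of the self-energy
\cite{aat}, as was done for L\'evy matrices in \cite{cizeau,tbt,abl}. Its fractional
moment and the Gaussian representation of stable quadratic forms come from \cite{bg1}.
The use of rare resonances is inspired by \cite{aw}, and the comparison of the typical
local density of states with the level spacing appears in \cite{tbt}. The two main new
steps are a bound on the off-diagonal Green function that remains valid down to the scale
$(\ln N)^C/N$, and an exactly solvable transfer operator at large energy.

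The plan is as follows. Section \ref{s:model} defines the model and states the results.
Section \ref{s:self} describes the self-energy of an added site, and Section \ref{s:off}
bounds the off-diagonal Green function. Section \ref{s:transfer} derives and solves the
transfer operator. Section \ref{s:ipr} deduces the I.P.R., and Section \ref{s:concl}
concludes.

\section{Random Cauchy matrices}\label{s:model}

\subsection{Model and notations}

The matrix $H$ is real symmetric. With the normalization of \cite{monthus}, its entries
$H_{ij}$, $i\le j$, are independent with density
\begin{equation}
\frac{a}{\pi(a^2+h^2)},\qquad a=\frac{\pi}{2N}.
\end{equation}
We set
\begin{equation}
L=\ln N,\qquad \kappa=\frac{2\pi}{3\sqrt3},\qquad E_c=\frac L\kappa .
\end{equation}
Fix $E_1\in(0,1)$ and $K\ge1$. All statements concern the eigenvectors $H\psi=\lambda\psi$,
$\|\psi\|_2=1$, in the window $E_1\le|\lambda|\le L^K$.

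\subsection{Statement of the results}

\begin{theorem}\label{t1}
For $\delta\in(0,1)$ and $A>0$ there is a constant $C$ such that, with probability tending
to one:

(a) every eigenvector in the window satisfies
$\|\psi\|_\infty^2\le L^C e^{(\kappa+\delta)|\lambda|}/N$;

(b) all but at most $NL^{-A}$ of them satisfy
$\|\psi\|_1^2\le L^C\max\{1,Ne^{-(\kappa-\delta)|\lambda|}\}$;

(c) every one of them has at least $N^{1-\delta}$ coordinates with
$|\psi(i)|\ge N^{-1-\delta}\|\psi\|_1$.
\end{theorem}

Since $\|\psi\|_1\|\psi\|_\infty\ge1$, the bounds (a) and (b) match. Taking $\delta$ small,
every eigenvector with $|\lambda|\le(1-\eps)E_c$ has $Y_2\le N^{-\eps/2}$. For
$|\lambda|\ge(1+\eps)E_c$, the eigenvectors in (b) have $\|\psi\|_1\le L^C$. Hence
$Y_2\ge L^{-2C}$, and all but $1/L$ of their weight lies on at most $L^{2C+1}$ sites.

\begin{theorem}\label{t2}
For $\delta,A>0$, with probability tending to one, all but at most $NL^{-A}$ eigenvectors
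in the window satisfy, for all $q>0$ simultaneously,
\begin{equation}
\Big|\frac{\ln Y_q}{\ln N}-\max\{1-q(1+x),\,(1-q)(1-x)\}\Big|\le\delta(1+q),
\qquad x=\min\Big(1,\frac{|\lambda|}{E_c}\Big).
\label{main}
\end{equation}
\end{theorem}

The exceptions are negligible locally as well, because each interval $[E-3,E+3]$ with
$3\le E\le L^K$ contains at least $cN/E^2$ eigenvalues with high probability. Indeed, on
average there are at least $cN/E^2$ disjoint pairs $(i,j)$ for which $|H_{ij}-E|\le1$ and
the squares of the other entries of rows $i,j$ sum to at most $1$. Each vector
$(e_i+e_j)/\sqrt2$ then has spectral weight at least $5/9$ in the interval. The eigenvalue
count concentrates by the bounded differences inequality, since one row changes it by
$O(1)$.

\subsection{Green function and conventions}

As $-H$ has the law of $H$, we consider only $E\in[E_1,L^K]$. We work at
\begin{equation}
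z=E+i\eta,\qquad \eta=\omega/N,\qquad \omega=L^P ,
\end{equation}
where $P$ is a large constant chosen last. The constants $c,C>0$ never depend on $P$, and
$U\lesssim V$ means $U\le L^CV$. A negative power of $\omega$ therefore absorbs all the
factors $L^C$.

It is convenient to keep $a$ fixed and let the size $n$ of the matrix vary. An event holds
{\it with overwhelming probability} (w.o.p.) if, for all $D$ and $C'$, it fails with
probability at most $N^{-D}$ for large $N$, uniformly in $E$ and in $|n-N|\le C'L$.
For $G=(H-z)^{-1}$ we write $\av f=\av{f(g)}=N^{-1}\sum_{k\le n}f(G_{kk})$, and
\begin{equation}
X=\av{|g|^{1/2}},\quad X_\pm=\av{(\re g)_\pm^{1/2}},\quad
W=\av{(\im g)^{1/2}},\quad \Lambda=\frac1{N^2}\sum_{k,l}|G_{kl}| .
\end{equation}
The order parameter is $W$. The Ward identity and the Cauchy--Schwarz inequality give
\begin{equation}
\sum_l|G_{kl}|^2=\frac{\im G_{kk}}\eta,\qquad \Lambda\le2W\omega^{-1/2}.
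\label{ward}
\end{equation}
A function $f\ge0$ on the closed upper half-plane is called {\it H\"older} if $f(0)\le1$
and $|f(g)-f(g')|\le C|g-g'|^{1/2}$.

\section{Statistical properties of the self-energy}\label{s:self}

\subsection{Adding one site}

Add a site $0$ with column $h$ and diagonal entry $H_{00}$. Primes refer to the enlarged
matrix, and $\EE_0,\PP_0$ to averages over the new entries at fixed $G$. With $v=Gh$ and
$u=z-H_{00}+h^TGh$, the Schur formulas read
\begin{equation}
G'_{00}=-\frac1u,\qquad G'_{kl}=G_{kl}-\frac{v_kv_l}u,\qquad \im u=\eta(1+\|v\|_2^2).
\label{schur}
\end{equation}
Consequently $|\av{|g|}'-\av{|g|}|\le1/\omega$, and for H\"older $f$
\begin{equation}
|\av f'-\av f|\le\frac{f(0)}N+C\,\frac{1+\|v\|_1}{N|u|^{1/2}}\le C\omega^{-1/2}.
\label{stab}
\end{equation}

We use two representations of $h$. The first is $h_k=s_k\xi_k$ with $s_k=a/|\xi_k'|$, where
all the $\xi_k,\xi'_k$ are independent standard Gaussian variables.

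For the second, let $S_k$ be the sum of the points $r$ of a Poisson process of intensity
$dr/(2Nr^{3/2})$ on $(0,\infty)$. Thus $N^2S_k$ has the law of a variable $\mathsf S$ with
density $e^{-\pi/(4s)}/(2s^{3/2})$, and for $b_k\ge0$
\begin{equation}
\sum_kb_kS_k\overset{d}{=}\Big(\frac1N\sum_k b_k^{1/2}\Big)^2\,\mathsf S .
\label{stable}
\end{equation}
At tail probability $U\in(0,1)$, the quantiles of $S_k$ and of $h_k^2$ both equal
$(NU)^{-2}+O(N^{-2})$. We may therefore take $S_k$ to be an increasing function of $|h_k|$
with $|S_k-h_k^2|\le CN^{-2}$. We approximate $u$ by
\begin{equation}
\hat u=z+\sum_kS_kG_{kk}.
\end{equation}
Then $\hat u-z$ is the sum of the points $w=rG_{kk}$ of a Poisson process $\Pi$, whose
intensity $\nu$ is given by
\begin{equation}
\int F\,d\nu=\Big\langle|g|^{1/2}\int_0^\infty F\Big(\rho\frac g{|g|}\Big)
\frac{d\rho}{2\rho^{3/2}}\Big\rangle .
\end{equation}
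We use the Mecke formula \cite{lp}:
$\EE\sum_{w\in\Pi}F(w,\Pi\setminus w)=\int\nu(dw)\,\EE F(w,\Pi)$ for $F\ge0$.

From now on we discard the event that a new diagonal entry or some $s_k$ exceeds $N^{10}$
in modulus, or that some $|\xi_k|$ exceeds $L$. We also discard the exceptional set of
Lemma \ref{l:wegner} below. These have total probability $O(N^{-9})$. All Green functions
are bounded by $N$, so the resulting errors are negligible in every estimate. On the
remaining event $\EE s_k\lesssim1/N$, and
\begin{equation}
|u-\hat u|\le\Delta:=|H_{00}|+L^2\sum_{k\ne l}s_ks_l|G_{kl}|+C\Lambda,\qquad
\frac{1+\|v\|_1}N\le Z:=\frac1N\Big(1+L\sum_{k,l}s_l|G_{kl}|\Big).
\end{equation}
The majorants $\Delta$ and $Z$ do not depend on $\xi$, and
\begin{equation}
\EE_0(\Delta+Z)\lesssim\Lambda+1/N .
\label{DZ}
\end{equation}

\subsection{Upper bound on the probability of a resonance}

\begin{lemma}\label{l:wegner}
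Suppose $X\ge L^{-K}$. Outside a set of $s$ of probability $e^{-cL^2}$, and for any
$H_{00}$,
\begin{equation}
\PP_\xi(|u|\le r)\lesssim r\quad(r>0),\qquad \EE_\xi|u|^{-1}\lesssim1 .
\end{equation}
If also $\av{|g|}\lesssim1$, the same holds for $\hat u$.
\end{lemma}

\pf Give site $k$ the weight $|G_{kk}|^{1/2}\le N^{1/2}$, and split the sites into two
groups of weight at least $NX/3$. Put $m=L^{-2K-4}$. The event $s_k^2|G_{kk}|\ge m$ has
probability at least $c|G_{kk}|^{1/2}/(Nm^{1/2})$. So it occurs for some $k$ in the first
group, except with probability $e^{-cL^2}$.

Fix this $k$. By Eq.~\eqref{ward}, the sites $l$ with $|G_{kl}|^2>|G_{kk}G_{ll}|/2$ satisfy
$\sum|G_{ll}|\le2/\eta$. Their weight is thus at most $2N\omega^{-1/2}\le NX/6$. Again
except with probability $e^{-cL^2}$, one of the other sites $l$ of the second group has
$s_l^2|G_{ll}|\ge m$.

Let $M_{ij}=s_iG_{ij}s_j$ and $t>0$. The Hermitian part of $1-2itM$ is at least $1$, and
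Schur complements inherit this property. Hence $|\det(1-2itM)|$ is at least the modulus of
its $\{k,l\}$ minor, which is at least $(1+4t^2m^2)/2$. Now use
$|\EE_\xi e^{it\xi^TM\xi}|=|\det(1-2itM)|^{-1/2}$ and $-1/w=i\int_0^\infty e^{itw}dt$:
\begin{equation}
\PP_\xi(|u|\le r)\le4r\,\EE_\xi\im\frac{-1}{u+ir}
\le Cr\int_0^\infty\frac{e^{-t\eta}\,dt}{(1+4t^2m^2)^{1/2}}\lesssim r .
\end{equation}
Since $|u|\ge\eta$, integrating over $r$ bounds $\EE_\xi|u|^{-1}$. The same proof applies to
$z+\sum h_k^2G_{kk}$, which differs from $\hat u$ by at most
$C\av{|g|}/N\le\eta\le|\hat u|$. \qedd

\subsection{From one added site to the average over sites}

\begin{lemma}\label{l:prop}
Fix $\eps\in(0,1]$. Let $\Phi=\av f$, where $0<f(G_{kk})\le N^C$, and let $b\ge N^{-C}$ be
deterministic.

(a) Suppose that, w.o.p., $\Phi\le b$ implies
$\EE_0[f(G'_{00});\,\Phi'\le(1+L^{-2})\Phi]\ge(1+\eps)\Phi$.
Then $\Phi\ge b/(1+\eps)$ w.o.p.

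(b) Suppose that $|\Phi'-\Phi|\le L^{-2}b$ always, and $\EE_0f(G'_{00})\le b$ w.o.p.
Then $\Phi\le(1+\eps)^2b$ w.o.p.
\end{lemma}

\pf Given $D$, choose $p=O(L)$ with $(1+\eps)^p=N^D$. The sites are exchangeable, so for
any function $\Psi\ge0$
\begin{equation}
\EE\Psi(\Phi')=\frac{n+1}N\,\EE\Big[\frac{\Psi(\Phi')}{\Phi'}f(G'_{00})\Big].
\label{exch}
\end{equation}
Write $a_n=\EE\Psi(\Phi)$ at size $n$.

For (a), take $\Psi(y)=\min(b/y,1+\eps)^p$. If $\Phi'\le(1+L^{-2})\Phi$, then
$\Psi(\Phi')/\Phi'\ge(1-o(1))\Psi(\Phi)/\Phi$. Since $\Psi(y)\le1$ for $y>b$, we get
$a_{n+1}\ge(1+\eps/2)(a_n-2)$. This forces $a_n\le C_\eps$, as otherwise the sequence would
exceed its upper bound $N^D$ within $O(L)$ steps.

For (b), take $\Psi(y)=\min(y/((1+\eps)b),1+\eps)^p$. Applying Eq.~\eqref{exch} on the set
$\Phi'>(1+\eps)b$ gives $a_{n+1}\le2+a_n/(1+\eps/2)$. After $O(L)$ steps, $a_n\le C_\eps$.

In both cases Markov's inequality bounds the failure probability by $C_\eps N^{-D}$. \qedd

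\subsection{Statistics of the diagonal elements}

\begin{lemma}\label{l:diag}
The following hold w.o.p.:
\begin{equation}
\av{|g|}\lesssim1,\qquad cE^{-1/2}\le X_-\le X\le CE^{-1/2},\qquad
W^2\gtrsim\eta,\qquad\Lambda\gtrsim1/N,
\label{apriori}
\end{equation}
and, for H\"older $f$,
\begin{equation}
|\EE_0f(G'_{00})-\EE_0f(-1/\hat u)|\lesssim\Lambda^{1/2}.
\label{compare}
\end{equation}
For each $\eps>0$ and $E\ge E_0(\eps)$, both $X$ and $X_-$ lie w.o.p. between
$(1-\eps)E^{-1/2}$ and $(1+\eps)E^{-1/2}$.
\end{lemma}

\pf If $X\le1$, then Eqs.~\eqref{ward}, \eqref{stable} and \eqref{DZ} show that $|u|\le CE$
with probability at least $1/2$. Apply Lemma \ref{l:prop}(a) to $f=|g|^{1/2}+L^{-K}$, using
Eq.~\eqref{stab} for the condition on $\Phi'$. This yields $X\ge cE^{-1/2}$.

Lemma \ref{l:wegner} now applies, and Lemma \ref{l:prop}(b) with $f=|g|$ gives
$\av{|g|}\lesssim1$. The bounds on $W$ and $\Lambda$ follow from
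$\im G_{kk}\ge\eta|G_{kk}|^2$, $\Lambda\ge\av{|g|}/N$ and $\av{|g|}\ge X^2/2$.

For H\"older $f$ we have
$|f(-1/u)-f(-1/\hat u)|\le C\Delta^{1/2}(|u|^{-1}+|\hat u|^{-1})$. Averaging first over
$\xi$ and then using Eq.~\eqref{DZ} proves Eq.~\eqref{compare}. Its right side is
$\lesssim\omega^{-1/4}$, which is negligible in the rest of this proof.

The variable $\re\hat u$ has the law of $E+X_+^2\mathsf S_1-X_-^2\mathsf S_2$, with
independent $\mathsf S_1,\mathsf S_2$. For $y<E$ its density therefore obeys
\begin{equation}
p(y)\le\min\Big\{\frac C{E-y},\ \frac{X_-}{2(E-y)^{3/2}}\Big\}.
\label{density}
\end{equation}
Split $\EE_0|\re\hat u|^{-1/2}$ at $|\re\hat u|=(1-\eps)E$. The first bound in
Eq.~\eqref{density} and Lemma \ref{l:prop}(b) give $X\le CE^{-1/2}$. The second bound then
gives $\EE_0|\hat u|^{-1/2}\le((1-\eps)E)^{-1/2}+C_\eps E^{-3/2}$, and hence the sharp upper
bound on $X$.

Finally, $\PP_0(|\hat u-E|\le\eps E)\ge\PP(\eta+X^2\mathsf S\le\eps E)$. This is bounded
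below for $E\ge E_1$ and tends to $1$ as $E\to\infty$. Lemma \ref{l:prop}(a) with
$f=(\re g)_-^{1/2}+L^{-K}$ gives both lower bounds on $X_-$. \qedd

In what follows, $G$ is assumed to satisfy the conclusions of Lemma \ref{l:diag} whenever
we average over new sites.

\subsection{Lower bound on the probability of a resonance}

\begin{lemma}\label{l:plant}
For $\eps\in(0,\frac14]$ there are constants $c_\eps,M>0$ with the following property. Let
$\gamma\ge ME^2(W^2+\eta)$. Let $\mathcal I$ be an event that is increasing in $(S_k)$ and
has probability at least $1-c_\eps$. Then
\begin{equation}
\PP_0(\mathcal I,\ \im\hat u\le\gamma,\ \re\hat u\in dy)\ge c_\eps E^{-2}\,dy
\qquad(|y|\le\eps E).
\end{equation}
If $\mathcal I$ is the sure event and $E\ge E_0(\eps)$, the constant on the right can be
taken to be $(1-C\eps)/2$.
\end{lemma}

\pf Consider the event
$\mathcal I\cap\{\sum_{w\in\Pi}|w|\le\eps E/2,\ \im\hat u\le\gamma/2\}$. By
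Eq.~\eqref{stable}, its probability is bounded below when $c_\eps$ is small and $M$ is
large. It tends to $1$ as $E\to\infty$ if $\mathcal I$ is sure.

To such a configuration add one point $w$ with $\re w=y-\re\hat u$ and $\im w\le\gamma/2$.
This preserves $\mathcal I$. Since $|\re w+E|\le2\eps E$, the new point is the unique
largest one, so the Mecke formula counts each resulting configuration once.

The condition on $\im w$ holds automatically for the sites with
$\im g\le\gamma|\re g|/(4E)$. The other sites contribute at most
$W(4E/\gamma)^{1/2}\le\eps X_-$ to $X_-$. So the intensity of admissible values of $\re w$
is at least $(1-\eps)X_-/[2((1+2\eps)E)^{3/2}]$. Lemma \ref{l:diag} concludes. \qedd

\section{Statistics of the off-diagonal elements}\label{s:off}

Near the mobility edge $W^2$ is of order $N^{-1+o(1)}$, and the error in
Eq.~\eqref{compare} must be smaller than $W$. The bound \eqref{ward} is far too weak for
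this. The following lemma gains a full factor $W$. Its idea is that a larger $\Lambda$
would make pairs of resonant sites violate the Ward identity.

\begin{lemma}\label{l:off}
$\Lambda\le\omega^{-1/5}W^2$ w.o.p.
\end{lemma}

\pf Let $Q=W/\Lambda^{1/2}$ and suppose that $Q\le2\omega^{1/10}$. Put
$R=\omega^{2/5}\Lambda$. By Eq.~\eqref{ward},
\begin{equation}
\tfrac14\omega^{1/5}W^2\le R\le16\,\omega^{-2/5},
\end{equation}
so $\gamma=R$ is allowed in Lemma \ref{l:plant}. Add two sites $0,\tilde0$ with columns
$h,\tilde h$. Define $u,\tilde u$ and the related quantities from the same $G$. Double
primes refer to the matrix of size $n+2$. The new $2\times2$ block of $G''$ is
\begin{equation}
-\begin{pmatrix}u&\beta\\ \beta&\tilde u\end{pmatrix}^{-1},\qquad
\beta=h^TG\tilde h-H_{0\tilde0}.
\label{block}
\end{equation}

{\it Step 1: the coupling $\beta$ is not small.} We have
$\PP(|h_k|\le ya)\le(1+c/y)^{-1}$. Hence, for $b_k\ge0$ not all zero,
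\begin{equation}
\PP\Big(\max_kb_k|h_k|\le ta\sum_kb_k\Big)\le Ct .
\end{equation}
Apply this to $\tilde h$ in each row of $G$. By Markov's inequality, the numbers
$b_k=\max_l|G_{kl}\tilde h_l|$ satisfy $\sum_kb_k\ge taN^2\Lambda/2$, except with
probability $Ct$. Applying it once more to $h$, with $t=1/L$, shows that
\begin{equation}
V:=\max_{k,l}|h_kG_{kl}\tilde h_l|\ge L^{-2}\Lambda
\label{V}
\end{equation}
with probability $1-O(1/L)$.

The event \eqref{V} is increasing in both $(S_k)$ and $(\tilde S_k)$. Let $\mathcal R$ be the
event that $R\le\re\hat u\le2R$ and $\im\hat u\le R$, for each of the two new sites. Two
successive applications of Lemma \ref{l:plant} show that $\mathcal R$ and Eq.~\eqref{V} hold
together with probability at least $cE^{-4}R^2$.

Both events depend only on the moduli of the entries. Flip the signs of the two entries
$h_k,\tilde h_l$ that realize $V$. The alternating sum of the four values of $\beta$ has
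modulus $4V$. So, given the moduli, $|\beta|\ge V$ with probability at least $1/4$.

{\it Step 2: the errors are small.} Consider the sum of $\Delta,\tilde\Delta,Z,\tilde Z$ and
of the majorant $|H_{0\tilde0}|+L^2\sum s_k\tilde s_l|G_{kl}|$ of $|\beta|$. It does not
depend on $\xi,\tilde\xi$, and its mean is $\lesssim\Lambda$. By Markov's inequality and
Lemma \ref{l:wegner}, the probability that it exceeds $L^{C_1}\Lambda$ while $\mathcal R$
occurs is $\lesssim L^{-C_1}R^2$. Fix $C_1$ so large that this is negligible compared with
$E^{-4}R^2$.

We obtain an event of probability $\gtrsim R^2$ on which
\begin{equation}
R/2\le|u|,|\tilde u|\le4R,\qquad L^{-2}\Lambda\le|\beta|\lesssim\Lambda,\qquad
Z+\tilde Z\lesssim\Lambda .
\end{equation}
On this event the block \eqref{block} has entries $O(1/R)$, and
$|G''_{0\tilde0}|\gtrsim\Lambda/R^2$. Each old entry $G_{kl}$ changes by at most
$C(|v_k|+|\tilde v_k|)(|v_l|+|\tilde v_l|)/R$. Therefore
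\begin{equation}
\Lambda''\ge\Lambda-L^C\Lambda^2/R,\qquad W''\le W+L^C\Lambda/R^{1/2},
\end{equation}
which implies $Q''\le Q+1$.

{\it Step 3: comparison with the Ward identity.} Let $\pi_n(r)=\PP(Q\le r)$ at size $n$,
for $r\le2\omega^{1/10}$. Since $R^2(\Lambda/R^2)^2=\omega^{-4/5}$, we have shown that
\begin{equation}
\EE\big[|G''_{0\tilde0}|^2;\,Q''\le r+1\big]\gtrsim\omega^{-4/5}\big(\pi_n(r)-N^{-D}\big).
\end{equation}
By exchangeability, Eq.~\eqref{ward} and $\av{|g|}''\lesssim1$, the left side is
$\lesssim\omega^{-1}\pi_{n+2}(r+1)+N^{-D}$. As $D$ is arbitrary,
$\pi_n(r)\le\frac12\pi_{n+2}(r+1)+N^{-D}$. Iterating $O(L)$ times from $r=\omega^{1/10}$
proves the lemma. \qedd

\begin{lemma}\label{l:reduce}
Let $f$ be H\"older with $f(g)\le C(\im g)^{1/2}$, and let $\Phi=\av f$. Then w.o.p. both
\begin{equation}
\EE_0f(G'_{00})\quad\text{and}\quad
\EE_0\big[f(G'_{00});\,|\Phi'-\Phi|\le C\omega^{-1/10}W\big]
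\end{equation}
equal $\EE_0f(-1/\hat u)+O(L^C\omega^{-1/10}W)$.
\end{lemma}

\pf The first claim is Eq.~\eqref{compare} combined with Lemma \ref{l:off}. If
$|\Phi'-\Phi|>C\omega^{-1/10}W$, then Eq.~\eqref{stab} gives $|u|^{1/2}\le\omega^{1/10}Z/W$.
In that case $f(-1/u)\le C\omega^{1/10}Z/(W|u|)$. By Lemma \ref{l:wegner} and
Eq.~\eqref{DZ}, the mean of this bound is
$\lesssim\omega^{1/10}\Lambda/W\le\omega^{-1/10}W$. \qedd

\section{Transfer operator at large energy}\label{s:transfer}

\subsection{The operator and its eigenfunction}

The relevant coordinate of a point $g$ of the upper half-plane is the logarithm of its
angle with the real axis, together with the sign of its real part. We set
\begin{equation}
t(g)=\frac1{2E}\operatorname{arsinh}\frac{\re g}{\im g},\qquad
f_\varphi(g)=(\im g)^{1/2}\varphi(t(g)).
\end{equation}
Note that $t(-1/g)=-t(g)$ and $|\nabla t|=1/(2E\im g)$. For bounded Lipschitz
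$\varphi\ge0$, we thus have $|\nabla f_\varphi|\le C(\im g)^{-1/2}$, and $f_\varphi$ is
H\"older.

For $T>0$, define with $\tau=\min(|t|,T)$
\begin{equation}
\mathcal K_T\varphi(t)=\int_\tau^T\varphi(-r)\,dr
+\mathbf 1_{t<0}\int_{-\tau}^\tau\varphi(r)\,dr
+\int_\tau^Tdr\int_{-r}^r\varphi(r')\,dr' .
\label{K}
\end{equation}
As the derivation below shows, the three terms describe a weak bond, a strong bond that
creates a resonance, and a weak bond onto a site made resonant by another bond.

Let
\begin{equation}
\varphi_c(t)=\sin\Big(\frac\pi3-\sqrt3\,t\Big).
\end{equation}
It satisfies $\int_{-r}^r\varphi_c=\sin(\sqrt3r)=\varphi_c(-r)-\varphi_c(r)$ and
$\varphi_c(-r)+\sin(\sqrt3r)=-\varphi_c'(r)$. Inserting these in Eq.~\eqref{K} gives the
exact identity
\begin{equation}
\mathcal K_T\varphi_c(t)=\varphi_c(t)-\varphi_c(T)\qquad(|t|\le T).
\label{eigen}
\end{equation}
The operator thus passes from contracting to expanding at the first positive zero of
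$\varphi_c$,
\begin{equation}
T_c=\frac\pi{3\sqrt3}=\frac\kappa2 .
\end{equation}
A similar selection by a cutoff and an oscillating eigenfunction is familiar for
travelling fronts \cite{bd}.

\subsection{Derivation of the operator}

\begin{lemma}\label{l:kernel}
Fix $T>0$, a bounded Lipschitz function $\varphi\ge0$ and a small $\eps>0$. Put
$\gamma=e^{-2ET}$. For $E\ge E_0(T,\varphi,\eps)$ the following hold, where the constant
multiplying $\eps$ does not depend on $\eps$.

(a) If $\inf\varphi>0$, then
\begin{equation}
\EE_0f_\varphi(-1/\hat u)\le
\big\langle(\im g)^{1/2}\,[\mathcal K_T\varphi(t(g))+C\eps]\big\rangle
+L^C(\eta+\gamma)^{1/2}.
\end{equation}

(b) If $ME^2(W^2+\eta)\le\gamma$, with $M$ as in Lemma \ref{l:plant}, then
\begin{equation}
\EE_0f_\varphi(-1/\hat u)\ge
\big\langle(\im g)^{1/2}\,[\mathcal K_T\varphi(t(g))-C\eps]\,
\mathbf 1_{|t(g)|\le T-\eps}\big\rangle .
\end{equation}
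\end{lemma}

\pf Write $f_\varphi(-1/\hat u)=\im\hat u\;J(\hat u)$, where
$J(\zeta)=\varphi(-t(\zeta))/((\im\zeta)^{1/2}|\zeta|)$. Since
$\im\hat u=\eta+\sum_{w\in\Pi}\im w$, the Mecke formula gives
\begin{equation}
\EE_0f_\varphi(-1/\hat u)=\eta\,\EE_0J(\hat u)
+\Big\langle(\im g)^{1/2}\int_0^\infty\frac{d\rho}{2\rho}\,
(\im w)^{1/2}\,\EE_0J(\hat u+w)\Big\rangle,\qquad w=\rho\frac g{|g|}.
\label{mecke}
\end{equation}
Fix $g$, and put $t=t(g)$ and $\theta=\im g/|g|$. Then $\im w=\rho\theta$ and
$|t|=\ln(1/\theta)/(2E)+O(1/E)$. For real $y$, consider the deterministic integral
\begin{equation}
k(y)=\int_0^\infty\frac{d\rho}{2\rho}\,(\im w)^{1/2}J(y+\re w+ib),\qquad
b=\max(\gamma,\im w).
\end{equation}
It is the integral of $\varphi(-t(\zeta))/|\zeta|$, with $\zeta=y+\re w+ib$, against the
measure $m(d\rho)=(\im w/b)^{1/2}d\rho/(2\rho)$. We need two elementary facts.

First, the part $\im w<\gamma$ has $m$-mass $1$. On the part $\im w\ge\gamma$, the variable
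$r=\ln(1/b)/(2E)$ gives $m(d\rho)=E\,dr$. For $\rho\le1$ this variable runs over
$[\tau,T]$, up to $O(1/E)$.

Second, at fixed $b$, the substitution $\re\zeta=b\sinh(2Er')$ gives
$d\re\zeta/|\zeta|=2E\,dr'$ and $t(\zeta)=r'$.

We now establish three estimates, uniformly in $g$.

\medskip\noindent{\it (i) For $|y|\ge1$, we have $k(y)\le C(E+\ln|y|)/|y|$.}
This follows from $|\zeta|\ge\max(\gamma,|\rho-|y||)$, by splitting the integral at
$\rho=|y|/2$ and $\rho=2|y|$.

\medskip\noindent{\it (ii) For $E/2\le y\le2E$,}
\begin{equation}
k(y)\le\frac Ey\Big[\int_\tau^T\varphi(-r)\,dr
+\mathbf 1_{t<0}\int_{-\tau}^\tau\varphi\Big]+O\Big(\frac{\ln E}E\Big),
\label{kii}
\end{equation}
{\it with equality when $|t|\le T-\eps$.}

For $\rho\le1$ we have $|\zeta|=y+O(1)$ and $t(\zeta)=r+O(\ln E/E)$, which produces the
first term. The range $\rho>1$, $|\rho-y|>y/2$ contributes $O(\ln E/E)$.

It remains to treat $|\rho-y|\le y/2$. If $\re g\ge0$, or if $\theta\ge E^{-2}$, this range
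also contributes $O(\ln E/E)$, and the second term of Eq.~\eqref{kii} is of that order too.
Otherwise use $y'=\re\zeta$ as the variable, so that $d\rho/\rho=dy'/(y-y')$. Replacing
$y-y'$ by $y$ costs $O(1/E)$. So does freezing $b$, which stays within a bounded factor of
$\max(\gamma,E\theta)$. The second fact above then produces the second term. The factor
$(\im w/b)^{1/2}$ is at most $1$, and equals $1$ here when $|t|\le T-\eps$.

\medskip\noindent{\it (iii) Near $y=0$,}
\begin{equation}
\frac1{2E^2}\int_{|y|\le\eps E}k(y)\,dy
=\int_\tau^Tdr\int_{-r}^r\varphi+O_\eps\Big(\frac{\ln E}E\Big).
\end{equation}
Integrate over $y$ first. For $\rho\le1$ the result is
$2E\int_{-r}^r\varphi+O_\eps(\ln E)$, and the first fact gives the main term. For
$1<\rho\le2\eps E$ the result is $O(E)$, and this range has $m$-mass $O(\ln E)$. For larger
$\rho$ it is $O(E/\rho)$.

\medskip\noindent{\it Proof of (a).}
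By Lemma \ref{l:wegner}, the event $\im\hat u<\gamma$ contributes $\lesssim\gamma^{1/2}$.
For the rest, use Eq.~\eqref{mecke} with $J(\zeta)\mathbf 1_{\im\zeta\ge\gamma}$ in place of
$J$. Its first term is $\lesssim\eta^{1/2}$. In its second term, $\im(\hat u+w)\ge b$.

For large $E$ we have $|\varphi'|\le E\varphi$, so $J(\zeta)$ decreases with $\im\zeta$. The
integral over $\rho$ is therefore at most $\EE_0k(\re\hat u)$. We estimate this mean in
three regions.

On $|\re\hat u-E|\le\eps E$ we use (ii). On $|\re\hat u|\le\eps E$ we use (iii), the density
being at most $(1+C\eps)/(2E^2)$ by Eq.~\eqref{density} and Lemma \ref{l:diag}. The remaining
region has probability $O_\eps(1/E)$ by Eq.~\eqref{stable}, and $k\le C/\eps$ there by (i).
The total is at most $\mathcal K_T\varphi(t)+C\eps$.

\medskip\noindent{\it Proof of (b).}
All terms in Eq.~\eqref{mecke} are nonnegative. Keep only $|t|\le T-\eps$,
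$\im\hat u\le\gamma$ and $\im w\ge E\gamma$. The omitted range $\im w<E\gamma$ lies in
$\rho\le1$ and has $m$-mass $O(\ln E)$. It changes (ii) and (iii) by $O(\ln E/E)$.

On the retained range, $\im(\hat u+w)=(1+O(1/E))b$. Taking the infimum of $J$ over
$0<\im\hat u\le\gamma$ thus changes it by at most $O(1/E)$ times its value for $\varphi=1$.
So (ii) and (iii) persist as lower bounds for this infimum.

By Eq.~\eqref{stable}, the event $\{|\re\hat u-E|\le\eps E,\ \im\hat u\le\gamma\}$ has
probability at least $1-\eps$. By Lemma \ref{l:plant}, on $\{\im\hat u\le\gamma\}$ the density
of $\re\hat u$ is at least $(1-C\eps)/(2E^2)$ in $[-\eps E,\eps E]$. Adding the two
contributions proves (b). \qedd

\subsection{Size of the order parameter}

\begin{lemma}\label{l:W}
For $\delta\in(0,1)$, uniformly in $E_1\le E\le L^K$,
\begin{equation}
\EE W\lesssim\big(\eta+e^{-(\kappa-\delta)E}\big)^{1/2},\qquad\qquad
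W^2\gtrsim e^{-(\kappa+\delta)E}\quad\text{w.o.p.}
\end{equation}
\end{lemma}

\pf {\it Upper bound.} For bounded $E$ it follows from $W\le X\le C$. For large $E$, take
$T=T_c-\delta/2$. Let $\varphi=\varphi_c$ on $[-T,T]$, extended by constants outside. Then
$\inf\varphi>0$, and $\mathcal K_T\varphi=\varphi-\varphi_c(T)$ on the whole line, with
$\varphi_c(T)>0$.

The average $\Phi=\av{f_\varphi}$ is comparable to $W$. For small $\eps$,
Lemmas \ref{l:reduce} and \ref{l:kernel}(a) and exchangeability give
\begin{equation}
\EE\Phi'\le(1-c)\,\EE\Phi+L^C\big(\eta+e^{-2ET}\big)^{1/2}.
\end{equation}
Iterate this $O(L)$ times, starting from $\Phi\le N$.

\medskip{\it Lower bound at bounded $E$.} Put $\gamma_1=ME^2(W^2+\eta)$. The event
$\mathcal I=\{\im\hat u\ge c(W^2+\eta)\}$ is increasing, and has probability close to $1$ for
small $c$. Lemma \ref{l:plant} with $\eps=1/4$ gives
\begin{equation}
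\EE_0\big(\im(-1/\hat u)\big)^{1/2}\ge cE^{-2}W\int_{\gamma_1}^{E/4}\frac{dy}y .
\end{equation}
For $E\le E_0$, this exceeds $3W$ whenever $W$ is below a small constant.
Lemmas \ref{l:reduce} and \ref{l:prop}(a) give $W\ge c$ w.o.p.

\medskip{\it Lower bound at large $E$.} Take $T=T_c+\delta/2$ and $\gamma=e^{-2ET}$. We may
assume $ME^2\eta\le\gamma/2$, since otherwise $W^2\gtrsim\eta$ already suffices.

On $[-T,T]$, the function $\varphi_c$ is positive exactly on $[-T,T_c)$. By
Eq.~\eqref{eigen} and the positivity of $\mathcal K_T$, we have
$\mathcal K_T(\varphi_c)_+\ge\varphi_c+|\varphi_c(T)|$ on $[-T,T]$. Cut off $(\varphi_c)_+$ in a
small neighborhood of $-T$, and set it to zero outside $[-T,T]$. Since $\mathcal K_T$ is
bounded from $L^1$ to $L^\infty$, we obtain a Lipschitz function $\varphi\ge0$ supported inside
$(-T,T)$, equal to $\varphi_c$ near $0$, with $\mathcal K_T\varphi\ge\varphi+c$ on its support.

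Suppose that $\gamma_1\le\gamma$. We claim that
\begin{equation}
\EE_0f_\varphi(-1/\hat u)\ge(1+c)\av{f_\varphi},\qquad
\EE_0f_\varphi(-1/\hat u)\ge cE^{-2}W .
\label{two}
\end{equation}
The first bound is Lemma \ref{l:kernel}(b) for small $\eps$. For the second, use the event
$\mathcal I\cap\{\im\hat u\le\gamma_1\le\re\hat u\le2\gamma_1\}$. By Lemma \ref{l:plant} its
probability is at least $cE^{-2}\gamma_1$. On it $t(\hat u)=O(\ln E/E)$, so
$f_\varphi(-1/\hat u)\ge cW/\gamma_1$.

Now let $f=f_\varphi+E^{-3}(\im g)^{1/2}$ and $\Phi=\av f$, so that $E^{-3}W\le\Phi\le CW$. For
large $E$, a convex combination of the two bounds \eqref{two} gives
$\EE_0f(-1/\hat u)\ge(1+c')\Phi$. The condition $\gamma_1\le\gamma$ holds whenever
$\Phi\le b:=cE^{-4}\gamma^{1/2}$. The errors in Lemma \ref{l:reduce} are smaller than
$L^{-2}\Phi$. Lemma \ref{l:prop}(a) therefore gives $\Phi\ge b/2$ w.o.p., and so
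$W^2\gtrsim\gamma$. \qedd

\section{Analysis of the Inverse Participation Ratios}\label{s:ipr}

Cover $[E_1,L^K]$ by a grid of energies $E$ with spacing $\eta$. If $|\lambda-E|\le\eta$, the
spectral decomposition of the $N\times N$ Green function gives
\begin{equation}
|\psi(i)|^2\le2\eta\,\im G_{ii}.
\label{spectral}
\end{equation}

\subsection{Largest component: proof of Theorem \ref{t1}(a)}

Regard $i$ as a site added to a matrix of size $N-1$. In this paragraph and the next,
$G,W,\Lambda$ refer to the smaller matrix. Let $\chi$ be a centered Gaussian vector with
covariance $\im G$. As in \cite{bg1}, the Cauchy characteristic function gives, for $r>0$,
\begin{equation}
\EE_0\exp\Big(-\frac{r^2}2h^T(\im G)h\Big)=\EE_\chi\exp(-ra\|\chi\|_1).
\label{laplace}
\end{equation}
The mean of $\|\chi\|_1$ is $\sqrt{2/\pi}\,NW$. As a function of standard Gaussian variables,
$\|\chi\|_1$ has Lipschitz constant at most $(\sum_{k,l}|\im G_{kl}|)^{1/2}\le N\Lambda^{1/2}$.
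Gaussian concentration and Lemma \ref{l:off} give
$\PP(\|\chi\|_1<NW/2)\le\exp(-c\omega^{1/5})$.

Taking $r=L^2/W$ in Eq.~\eqref{laplace}, Markov's inequality shows that
$\im u\ge L^{-4}W^2$ w.o.p. The diagonal element of the enlarged matrix has imaginary part at
most $1/\im u$, which is $\lesssim e^{(\kappa+\delta)E}$ by Lemma \ref{l:W}. A union bound over
the sites and the grid, together with Eq.~\eqref{spectral}, proves (a).

\subsection{Sum of the components: proof of Theorem \ref{t1}(b)}

By Eq.~\eqref{spectral}, $\|\psi\|_1\le(2\eta)^{1/2}NW$. Call a grid point bad if
\begin{equation}
W>L^{C_2}\big(\eta+e^{-(\kappa-\delta)E}\big)^{1/2}.
\end{equation}
Near any other grid point,
\begin{equation}
\|\psi\|_1^2\le2L^{2C_2}\big(\omega^2+\omega Ne^{-(\kappa-\delta)E}\big),
\end{equation}
which is the bound in (b).

By Lemma \ref{l:W}, a given grid point is bad with probability $\lesssim L^{-C_2}$. The number of
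eigenvalues within $\eta$ of it is at most $2\omega\av{\im g}\lesssim\omega$ w.o.p. There are
$O(L^K/\eta)$ grid points. The expected number of eigenvalues near bad points is thus
$\lesssim NL^{K-C_2}$. Choosing $C_2$ large and applying Markov's inequality proves (b).

\subsection{Small components: proof of Theorem \ref{t1}(c)}

We use a net argument in the spirit of \cite{rv}. Rescale $\psi$ so that $\|\psi\|_1=1$, and
suppose that fewer than $N^{1-\delta}$ coordinates reach $N^{-1-\delta}$ in modulus. Round these
coordinates to $N^{-2}\mathbb Z$ and set the others to zero. The resulting vector $\phi$
satisfies $\|\psi-\phi\|_\infty\le N^{-1-\delta}$ and $\|\phi\|_1\ge2/3$. There are at most
$\exp(CN^{1-\delta}L)$ such vectors.

For fixed $\phi$, the variables $(H\phi)_i$ with $i$ outside the support of $\phi$ are independent
Cauchy variables of scale $a\|\phi\|_1\ge1/N$. Except with probability $e^{-cN}$, at least $N/3$
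of them exceed $1/N$ in modulus. By a union bound, this holds for all $\phi$ at once.

Moreover $\PP(\sum_k|H_{ik}|>L^2)=O(1/L)$. So, with probability tending to one, fewer than $N/6$
rows have a sum of moduli above $L^2$. Some $i$ outside the support of $\phi$ must then satisfy
\begin{equation}
\frac1N<|(H\phi)_i|\le|\lambda||\psi(i)|+L^2\|\psi-\phi\|_\infty\le(L^K+L^2)N^{-1-\delta}.
\end{equation}
This is impossible for large $N$, which proves (c).

\subsection{Multifractality of the I.P.R.: proof of Theorem \ref{t2}}

Put $\mathcal N=N^{1-x}$ and fix a small $\eps>0$. Apply Theorem \ref{t1} with $\delta$ small in
terms of $\eps$, and use $\|\psi\|_\infty\le1$ when $x=1$. All but $NL^{-A}$ eigenvectors satisfy
\begin{equation}
\|\psi\|_\infty^2\le N^\eps/\mathcal N,\qquad
N^{-\eps}\mathcal N\le\|\psi\|_1^2\le N^\eps\mathcal N ,
\end{equation}
where the lower bound comes from $\|\psi\|_1\|\psi\|_\infty\ge1$.

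(i) Let $q\ge\frac12$. The coordinates smaller than $1/(2\|\psi\|_1)$ carry at most half of the
weight, so at least $1/(2\|\psi\|_\infty^2)$ coordinates are not smaller. Hence
\begin{equation}
\frac{(2\|\psi\|_1)^{-2q}}{2\|\psi\|_\infty^2}\le Y_q\le\|\psi\|_1\|\psi\|_\infty^{2q-1}.
\end{equation}
Both sides equal $\mathcal N^{1-q}N^{O(\eps(1+q))}$.

(ii) Let $0<q<\frac12$. Theorem \ref{t1}(c) and H\"older's inequality give
\begin{equation}
N^{1-\eps}\big(N^{-1-\eps}\|\psi\|_1\big)^{2q}\le Y_q\le N^{1-2q}\|\psi\|_1^{2q}.
\end{equation}
Both sides equal $N^{1-q(1+x)+O(\eps)}$.

As $\eps$ is arbitrary, Eq.~\eqref{main} follows. The generalized dimensions are therefore
\begin{equation}
D(q)=\frac{1-q(1+x)}{1-q}\quad\big(0<q\le\tfrac12\big),\qquad\qquad
D(q)=1-x\quad\big(q\ge\tfrac12\big).
\end{equation}

\section{Conclusion}\label{s:concl}

We have proved that Cauchy matrices have a mobility edge at $E_c=\frac{3\sqrt3}{2\pi}\ln N$.
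The constant is fixed by the first zero of the eigenfunction $\sin(\pi/3-\sqrt3\,t)$ of the
transfer operator.

At nonzero finite energies, and more generally for $E_1\le|E|\ll\ln N$, the dimensions are
$D(q)=1$. This agrees with the delocalization predicted in \cite{tbt} and rules out the
criticality proposed in \cite{monthus} for these states. For $|E|=xE_c$ with $0<x<1$, the
states are delocalized but non-ergodic, with $D(q)=1-x$ for $q\ge\frac12$. From $E_c$ up to
any power of $\ln N$, the spectrum \eqref{strong} of \cite{monthus} holds exactly.

The proof uses the exact Cauchy law and excludes a fixed neighborhood of zero energy. Above
the edge it confines the states to $(\ln N)^C$ sites, not to a bounded number, and it allows
$N(\ln N)^{-A}$ exceptions. The width of the critical window around $E_c$ and the level
statistics within it are not determined here.

\end{document}
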